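# The MacPhersonian conjecture and the uniform Las Vergnas conjecture are false

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for all large $n$ and all $4\le r\le n-4$, the MacPhersonian $\mathrm{MacP}(r,n)$ is not homotopy equivalent to the real Grassmannian. Already in rank 4 its total mod 2 Betti number grows at least exponentially in $n$. We also construct, in every rank $r\ge147$, a uniform oriented matroid with no simplicial tope.

## 1. Introduction

Pseudoline arrangements contain triangles, and triangle flips connect any two simple arrangements of the same size. Miyata [Mi] studied how much of this flexibility survives beyond rank 3. We settle two central forms of that question, one global and one local.

### The global question

The *MacPhersonian* $\mathrm{MacP}(r,n)$ is the poset of rank $r$ oriented matroids on $n$ labelled elements, ordered by weak maps. Thus $M\le M'$ if a chirotope of $M$ is obtained from one of $M'$ by setting some values to zero. We identify posets with their order complexes.

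The MacPhersonian conjecture [Ma, MZ] asserts that $\mathrm{MacP}(r,n)$ is homotopy equivalent to $\mathrm{Gr}(r,\mathbb R^n)$. It is elementary in rank 1, and was proved in rank 2 by Babson [Ba] and in rank 3 by Dobbins [Do]. Anderson and Davis [AD] showed that the Stiefel–Whitney classes lift to the MacPhersonian. A published proof of the full conjecture was retracted (see [Mn]). Liu [L2] disproved a more general conjecture on combinatorial Grassmannians, leaving the MacPhersonian case open.

Homology has coefficients in $\mathbb F_2$ throughout. Put $b(X)=\dim H_*(X)$, so that $b(\mathrm{Gr}(r,\mathbb R^n))=\binom nr$.

**Theorem A.** *There is $n_0$ such that for all $n\ge n_0$ and $4\le r\le n-4$,*
$$b(\mathrm{MacP}(r,n))\ \ge\ \binom nr+2^{n/30}.$$

Together with [Ba, Do] and duality, this decides the conjecture for every $n\ge n_0$: it holds if and only if $\min(r,n-r)\le3$.

### The local question

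Las Vergnas [LV] conjectured that every simple oriented matroid has a simplicial tope. Miyata [Mi] proved this for uniform matroid polytopes of rank 4. Gu and Knauer [GK] recently found a non-uniform counterexample of rank 7 and deduced that mutation graphs can be disconnected. They ask whether uniform counterexamples exist.

**Theorem B.** *If $q+48<r<2q-48$, there is a uniform oriented matroid of rank $r$ on $3q$ elements with no simplicial tope. In particular, for every $r\ge147$ some mutation graph of rank $r$ has an isolated vertex.*

We do not settle the stable comparison of $\mathrm{MacP}(r,\infty)$ with $BO(r)$, or Las Vergnas' conjecture in rank 4.

### Method and tools

Sections 2 and 3 construct a multigraph on four vertices whose space of liftings has exponentially many components. The construction starts from Liu's random perturbation of the affine braid arrangement [L1, L2] and adds one pseudoplane, which prevents the perturbation from collapsing. Section 4 turns these components into homology of the fixed set of a 2-group acting on $\mathrm{MacP}(4,n)$. Smith theory then gives Theorem A. Section 6, which is independent, proves Theorem B.

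We use basic oriented matroid theory as in [B+], and in particular the following results.

* **(F1)** An alternating sign function is a chirotope if its support is the set of bases of a matroid and it satisfies the three-term Grassmann–Plücker relations [B+, Theorem 3.6.2].
* **(F2)** An odd sign function $\tau$ on the signed circuits defines a single-element lifting if and only if it does so on every restriction of corank 2. Each signed circuit $Z$ then lifts to a circuit with sign $\tau(Z)$ at the new element. This is the dual of [B+, Theorem 7.1.8].
* **(F3)** Oriented matroids with at most seven elements are realizable [B+, §8.3].
* **(F4)** A lifting of a realized oriented matroid by an element $p$ gives a zonotopal tiling, whose tiles correspond to the covectors positive at $p$ (Bohne–Dress, [B+, Theorem 2.2.13]).
* **(F5)** If a finite 2-group $G$ acts on a finite poset $P$, then $b(P^G)\le b(P)$ (Smith–Floyd, [Br, Chapter III]).

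## 2. Liftings of graphs

Let $\Gamma$ be a loopless multigraph on $\{1,2,3,4\}$ in which all pairs of vertices are adjacent. Directed paths and oriented cycles, including digons, are treated as 1-chains.

A *lifting* of $\Gamma$ is a function $\tau$ from oriented cycles to $\{0,+,-\}$ with $\tau(-Z)=-\tau(Z)$ that satisfies the *theta condition*. This says that for any three internally disjoint paths $P_1,P_2,P_3$ with the same ends, the signs
$$\tau(P_1-P_2),\quad\tau(P_2-P_3),\quad\tau(P_3-P_1)$$
are all zero or include both $+$ and $-$. By (F2), these are the liftings of the graphic oriented matroid.

A lifting is *generic* if it never vanishes. Write $\tau\le\tau'$ if $\tau(Z)\in\{0,\tau'(Z)\}$ for all $Z$. Let $L(\Gamma)$ be the poset of **nonzero** liftings.

**Lemma 2.1.** *On a subgraph with at most six edges, every lifting has the form $\tau(Z)=\operatorname{sign}\omega(Z)$ for a real linear function $\omega$ on the cycle space.*

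*Proof.* By (F3), the lifted oriented matroid on these edges and $p$ is realized by vectors $v_e,v_p$. Graphic matroids are uniquely representable up to linear maps and scaling. So after positive rescaling, the $v_e$ are the standard graphic vectors modulo $v_p$. Define $\omega$ by $\sum_eZ(e)v_e+\omega(Z)v_p=0$. ∎

Thus any argument involving at most six edges may treat signs of cycles as real linear inequalities.

Call a triangle *standard* if it is oriented as $234$, $143$, $124$ or $132$. The four standard triangles of a $K_4$-subgraph, called its *faces*, sum to zero.

**Lemma 2.2.** *Linearly order the edges from $i$ to $j$, for all $i\ne j$, so that reversing the edges reverses the order. Let $\sigma$ be an odd $\pm$-valued function on oriented triangles such that:*

*(a) replacing a directed edge of a triangle by a larger one never decreases $\sigma$;*

*(b) no $K_4$-subgraph has four faces of the same sign.*

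*Then $\sigma$ extends to a generic lifting with $\sigma(e'-e)=+$ whenever $e'>e$.*

*Proof.* Choose a direction for each of the three 4-cycles of the simple graph $K_4$. For a 4-cycle $Z$ of $\Gamma$ in a chosen direction, put $\sigma(Z)=+$ if some chord splits $Z$ into two positive triangles, and $\sigma(Z)=-$ otherwise. Extend by oddness. By (a), the signs of 4-cycles are also monotone in each edge.

It is impossible for one chord to split $Z$ into two positive triangles while another splits it into two negative triangles. For parallel chords this would contradict (a), and for crossing chords it would contradict (b). Hence the theta condition holds for paths of lengths $(1,2,2)$.

The other possible lengths are $(1,1,1)$, $(1,1,2)$ and $(1,1,3)$. For these the theta condition is transitivity of the order or monotonicity. ∎

## 3. A lifting space with many components

**Theorem 3.1.** *For all large $N$ there is a multigraph $\Gamma$ as above, with $29N+9$ edges, such that at least $2^{4N}$ components of $L(\Gamma)$ contain a generic lifting.*

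### 3.1. The graph and its liftings

A *node* is an integer labelled with a type in $\{1,2,3,4\}$. We use five sets of nodes, with the subscript giving the type:
$$V_1=[0,4N],\qquad V_2^0=[0,N],\qquad V_2^1=[4N,5N],\qquad V_3=[0,N],\qquad V_4=[0,N].$$

Nodes $x,y$ of types $i\ne j$ determine a directed edge $xy$ from $i$ to $j$, of *gain* $y-x$. Put $yx=-xy$, and identify edges with the same tail, head and gain. This defines a multigraph $\Gamma_0$.

Let $f_0,f_1$ be the edges from 1 to 2 of gains $0,1$. Obtain $\Gamma$ by adding one edge $h$ from 1 to 2, of gain $1/2$. Order parallel edges by gain.

The classes $12,13,14,23,24,34$ have $9N+2$, $5N+1$, $5N+1$, $4N+2$, $4N+2$, $2N+1$ edges, for a total of $29N+9$. An edge from 2 to 3 or from 2 to 4 has gain in $[-N,N]$ or in $[-5N,-3N]$. Give it *colour* 0 or 1, respectively.

Let $\xi$ assign a sign to each undirected edge of $\Gamma_0$. Define $\sigma=\sigma_\xi$ on standard triangles $T$ as follows.

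1. If $T\subset\Gamma_0$ has nonzero total gain, $\sigma(T)$ is the sign of that gain.
2. If $T\subset\Gamma_0$ has gain zero, $\sigma(T)=\epsilon\prod_{e\in T}\xi(e)$, where $\epsilon=-1$ for type $132$ and $\epsilon=+1$ otherwise.
3. If $T$ contains $h$, let $k$ be the colour of its unique coloured edge. Give $T$ the sign of the triangle obtained by replacing $h$ with $f_k$.

**Lemma 3.2.** *For $N\ge2$, $\sigma$ extends to a generic lifting as in Lemma 2.2.*

*Proof.* On $\Gamma_0$, condition (a) is clear. The gains of the four faces of a $K_4$ sum to zero. If they are not all zero, both signs occur. If they are all zero, the product of the four signs is $-1$. This proves (b) on $\Gamma_0$.

An instance of (a) or (b) involving $h$ and only one colour $k$ reduces to $\Gamma_0$ on replacing $h$ by $f_k$.

For the remaining instances, note that every positive triangle has gain at least $-1/2$, and every negative triangle has gain at most $1/2$. Increasing an edge to one of the other colour raises the gain by at least $2N$, so (a) holds. In a $K_4$ with both colours, the face $234$ has gain of absolute value at least $N$. Four equal signs would force all four gains into $[-3/2,3/2]$, so (b) holds. ∎

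Call $\xi$ *rich* if it has the following property. Let $V$ be any of the five node sets and $W$ any set of at most 12 nodes. Then there is $y\in V\setminus W$ for which the signs $\xi(xy)$, over all $x\in W$ of type different from $y$, take arbitrarily prescribed values.

**Lemma 3.3.** *A uniformly random $\xi$ is rich with probability tending to 1.*

*Proof.* Fix $V$, $W$ and the prescribed values. Each candidate $y$ involves at most 12 distinct edges, so it succeeds with probability at least $2^{-12}$.

Two candidates involve a common edge only if their difference is a difference of two members of $W$. There are at most 132 such nonzero differences. So at least $(N-11)/133$ candidates involve pairwise disjoint sets of edges. A union bound gives failure probability $O(N^{12})(1-2^{-12})^{(N-11)/133}$, which tends to zero. ∎

### 3.2. A set of signs that cannot change

Fix a rich $\xi$. We define three families of cycles.

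**Node triangles.** Let $\mathcal T$ consist of the standard triangles spanned by three nodes of different types. They have gain zero. In the $K_4$ spanned by four nodes of different types, the face signs have product $-1$. So one face, the *odd face*, has the opposite sign to the other three.

**Unit digons.** Let $\mathcal D$ consist of the $\sigma$-positive digons
$$\delta(u,y)=(u-1)y-uy,$$
where $u-1,u\in V_1$ and $y$ has type other than 1.

**Barrier triangles.** For each $k\in\{0,1\}$, choose $u\in V_1$ and $v\in V_2^k$ with $uv=f_k$. For a node $y$ of type 3 or 4, let $P_y$ be the path $uy+yv$.

Suppose that $z\in V_3$ and $w\in V_4$ satisfy $\sigma(P_z-f_k)=\sigma(P_w-f_k)$. Then the faces $132$ and $124$ of the $K_4$ on $u,v,z,w$ have opposite signs. Its other two faces therefore have equal signs. Their sum is $P_w-P_z$, and changing $\xi(zw)$ changes both signs.

By richness we can thus choose first $z,z'\in V_3$ and then $w,w'\in V_4$ so that:

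* $\sigma(P_y-f_k)=(-1)^k$ for $y=z,w,z',w'$;
* in the cyclic sequence $P_z,P_w,P_{z'},P_{w'}$, each path minus its predecessor is a sum of two $\sigma$-positive triangles from $\pm\mathcal T$.

Call these four paths the *$k$-barrier*. By rule 3, they satisfy $\sigma(P_y-h)=(-1)^k$.

Let $\mathcal S$ consist of $\mathcal T$, $\mathcal D$ and the eight triangles $P_y-h$ from the two barriers.

**Proposition 3.4.** *Let $\tau$ be a lifting with $\tau(Z)\in\{0,\sigma(Z)\}$ for all $Z\in\mathcal S$. If $\tau$ vanishes on one member of $\mathcal S$, then $\tau=0$.*

*Proof.* We use Lemma 2.1 throughout. "Vanishes" refers to $\tau$.

*Step 1: some member of $\mathcal T$ vanishes.*

Let $u,y,y'$ have different types, with $u$ of type 1. Put $T_u=uy+yy'+y'u$. The identity
$$\delta(u,y)=T_{u-1}-T_u+\delta(u,y')\tag{1}$$
involves five edges. If $\delta(u,y)$ vanishes, use richness to choose $y'$ with $\sigma(T_{u-1})=+$ and $\sigma(T_u)=-$. The three terms on the right are $\tau$-nonnegative, so they all vanish.

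Suppose instead that $P-h$ vanishes for a path $P$ of the 0-barrier. Let $P'$ be its predecessor. Then
$$P-h=(P-P')+(P'-h)$$
is a sum of three $\tau$-nonnegative triangles in one $K_4$. They all vanish, and two belong to $\pm\mathcal T$. For the 1-barrier, use the successor $P'$ and $h-P=(h-P')+(P'-P)$.

*Step 2: every member of $\mathcal T$ vanishes.*

If an odd face vanishes, so do the other three faces of its $K_4$. We use this to propagate vanishing from any node triangle $T$ to any other, $T'$. By passing through a third triangle, we may assume that they have no common node.

Choose $\ell\in\{8,9\}$ with $(-1)^\ell\sigma(T)=\sigma(T')$. Choose types $m_0,\dots,m_\ell$ such that:

* consecutive terms differ;
* the first four terms are distinct, and so are the last four;
* $m_0$ is the type missing from $T$, and $m_\ell$ is the type missing from $T'$.

This is possible because any two vertices of $K_4$, equal or not, are joined by walks of lengths 2 and 3.

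We first build an abstract graph with typed nodes and signed edges, giving its triangles signs by rule 2. Start with $T^0=T$. At stage $i$, join a new node of type $m_{i-1}$ to the three nodes of $T^{i-1}$. The three new edge signs can produce any signs on the three new faces for which the product over all four faces is $-1$. Choose them so that $T^{i-1}$ is the odd face. Let $T^i$ be the face missing type $m_i$.

The signs of the $T^i$ alternate, so $T^\ell$ has the type and sign of $T'$. It consists of the last three new nodes. None of these is adjacent to $T^0$, because $T^3$ contains no node of $T^0$.

Negating all edges at a node preserves every triangle sign. By doing this at nodes of $T^\ell$, we can make its three edge signs agree with those of $T'$. Identify $T^\ell$ with $T'$. Then use richness to embed the at most six remaining nodes, one at a time, preserving all edge signs. Vanishing now propagates along $T^0,\dots,T^\ell$.

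*Step 3: every cycle vanishes.*

By Step 2, $P-f_k$ vanishes for each path $P$ of the $k$-barrier. The barrier inequalities give $\tau(f_0-h)\ge0$ and $\tau(h-f_1)\ge0$. Also $\tau(f_1-f_0)\ge0$, since $f_1-f_0\in\mathcal D$. Hence all three digons vanish.

By (1), $\tau(\delta(u,y))$ is now independent of $y$. Since $\delta(u,y)=\delta(u+1,y+1)$, it is also independent of $u$. So all of $\mathcal D$ vanishes. Consecutive parallel edges of $\Gamma_0$ at vertex 1 form members of $\mathcal D$. Therefore all digons of $\Gamma$ at vertex 1 vanish.

Every edge not at vertex 1 lies in a node triangle through vertex 1. It follows that all triangles through vertex 1 vanish. Every remaining cycle is a sum of such triangles within a subgraph with at most six edges. ∎

*Proof of Theorem 3.1.* By Proposition 3.4, the set of liftings that agree with $\sigma_\xi$ on $\mathcal S$ is closed downwards in $L(\Gamma)$. It is clearly closed upwards. Hence the signs on $\mathcal T$ are constant on the component of $\sigma_\xi$.

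Fix nodes of types 2 and 3. For random $\xi$, the $4N+1$ triangles they form with $V_1$ have independent uniform signs. For large $N$, at least half of all $\xi$ are rich. So rich choices of $\xi$ produce at least $2^{4N}$ sign patterns on $\mathcal T$, and hence at least that many components. ∎

## 4. From liftings to the MacPhersonian

**Theorem 4.1.** *Let $\Gamma$ be as in Section 2, with $m$ edges. If $c$ components of $L(\Gamma)$ contain a generic lifting, then*
$$b(\mathrm{MacP}(4,2m+4))\ge c-1.$$

### 4.1. A group action

Let $J=\{j_1,j_2,j_3,j_4\}$. Our ground set is
$$E=J\sqcup\{e^+,e^-:e\in E(\Gamma)\}.$$
Put $O=J\sqcup E(\Gamma)$. Let $I$ be the set of *incidences*: the pairs $(a,j_a)$, and the pairs $(a,e)$ with $a$ an end of $e$. For variables $x_\eta$, $\eta\in I$, consider the vectors
$$v(j_a)=x_{a,j_a}\mathbf e_a,\qquad v(e^\pm)=x_{a,e}\mathbf e_a\pm x_{b,e}\mathbf e_b,\tag{2}$$
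where $a<b$ are the ends of $e$. These represent frame matroids in the sense of Zaslavsky.

Negating $x_\eta$ induces a signed permutation $\rho_\eta$ of $E$. For $\eta=(a,j_a)$, $(a,e)$, $(b,e)$ it is, respectively,
$$j_a\mapsto-j_a,\qquad e^\pm\mapsto-e^\mp,\qquad e^\pm\mapsto e^\mp.$$
These commuting involutions act on $\mathrm{MacP}(4,2m+4)$. Put $g_a=\prod_{(a,o)\in I}\rho_{a,o}$. Let $\mathcal F$ be the fixed poset of $G=\langle g_1,\dots,g_4\rangle$. By (F5), it suffices to prove $b(\mathcal F)\ge c-1$.

Let $M\in\mathcal F$. Invariance has three consequences.

* The element $e^+$ is a loop if and only if $e^-$ is.
* If $J$ contains no loop, it is a basis. Otherwise some $g_a$ would change exactly one sign of a circuit of size at least two in $J$.
* If $J$ is a basis, the coordinate signs of $e^\pm$ with respect to $J$, read from the fundamental circuits, have the form $\alpha_{a,e}\mathbf e_a\pm\alpha_{b,e}\mathbf e_b$ with $\alpha_{a,e},\alpha_{b,e}\in\{0,+,-\}$. Indeed, $g_i$ forces the $i$-th coordinate to vanish when $i$ is not an end of $e$, and $g_b$ exchanges $e^+$ with $e^-$.

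Let $\mathcal U\subset\mathcal F$ be the set where $J$ is a basis and all $\alpha_{a,e}=+$. It is closed upwards. Let $\mathcal C$ be its downward closure in $\mathcal F$, and put $\mathcal B=\mathcal C\setminus\mathcal U$.

**Lemma 4.2.** *The map $H_*(\mathcal F)\to H_*(\mathcal F,\mathcal F\setminus\mathcal U)=H_*(\mathcal C,\mathcal B)$ is surjective.*

*Proof.* We sum over reflected copies of a cycle, as is standard for reflection groups. Let $R$ be generated by the $\rho_{a,e}$ with $e$ an edge. Since $\rho_{a,e}$ negates $\alpha_{a,e}$, we have $\rho\mathcal C\cap\mathcal U=\varnothing$ for $1\ne\rho\in R$.

We claim that every simplex of $\mathcal B$ is fixed by a nonidentity element of $R$. Let $M$ be its largest vertex. If $j_a$ is a loop of $M$, use $g_a\rho_{a,j_a}$. Otherwise some $\alpha_{a,e}$ is zero. Then $e^+,e^-$ are loops, or are parallel with the relative sign for which $\rho_{a,e}$ fixes $M$. In every invariant weak image of $M$, they are again both loops or parallel with that same relative sign. So $\rho_{a,e}$ fixes the simplex.

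Let $z$ be a relative cycle of $(\mathcal C,\mathcal B)$. Each simplex of $\partial z$ has a stabilizer of even order, so $\sum_{\rho\in R}\rho z$ is a cycle of $\mathcal F$. It maps to $z$. ∎

### 4.2. The lifting of an invariant oriented matroid

For an oriented cycle $Z$, let $Z^+\subset I$ be the set of head incidences of its edges, and $Z^-$ the set of tail incidences. Write $x^H=\prod_{\eta\in H}x_\eta$. Put
$$B_Z=\{e^-:e\in Z\}\cup\{j_a:a\text{ is not on }Z\}.$$
Order $B_Z$ so that its determinant in (2) is a monomial with positive coefficient times $x^{Z^+}-x^{Z^-}$. For $M\in\mathcal U$ with chirotope $\chi$, define
$$\tau_M(Z)=\chi(J)\chi(B_Z).$$

**Lemma 4.3.** *The function $\tau_M$ is a lifting, and $M\mapsto\tau_M$ preserves order.*

*Proof.* Only the theta condition needs proof. Let $\Theta$ consist of internally disjoint paths $P_1,P_2,P_3$ from $a$ to $b$, with first edges $e_1,e_2,e_3$. Put $Z_i=P_{i+1}-P_{i+2}$, with indices modulo 3. The set
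$$Y=\{e^-:e\in\Theta\}\cup\{j_i:i\text{ is not on }\Theta\}$$
has five elements. The Grassmann–Plücker relation for $J-j_a$ and $Y$ has terms $\pm\chi(J-j_a,y)\chi(Y-y)$. The first factor is nonzero only for $y=e_1^-,e_2^-,e_3^-$.

The graph $\Theta-e_i$ is the cycle $Z_i$ with a possibly empty pendant path. Replacing the pendant edge at a leaf $l$ by $j_l$ multiplies the chirotope value by a sign independent of $M$, because the other three elements lie in the span of $J-j_l$. Repeating this shows that the three terms are $\epsilon_i\tau_M(Z_i)$, with signs $\epsilon_i$ independent of $M$.

Positive values of the variables in (2) give members of $\mathcal U$ with any prescribed nonconstant $\pm$ pattern on $Z_1,Z_2,Z_3$. If $(\epsilon_i)$ were nonconstant, taking it as this pattern would violate the relation. So the $\epsilon_i$ are equal, and the relation is the theta condition. ∎

Let $\mathcal Z\subset\mathcal C$ be the downward closure of $\{M\in\mathcal U:\tau_M=0\}$.

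### 4.3. A map to a sphere

Call $H\subset I$ *covering* if it contains an incidence $(a,o)$ for each vertex $a$. For such $H$, define the Minkowski sum
$$Q_H=\sum_{a=1}^4\operatorname{conv}\{\mathbf e_o:(a,o)\in H\}\subset\mathbb R^O.$$
Put $Q=Q_I$ and $d=\dim Q$. Let $\pi:E\to O$ forget superscripts. For $M\in\mathcal C$, let $Q(M)$ be the convex hull of the vectors $\sum_{y\in B}\mathbf e_{\pi(y)}$ over all bases $B$ of $M$. This polytope increases with $M$.

**Lemma 4.4.** *For $M\in\mathcal C$ we have $Q(M)\subset Q$. If $M\in\mathcal B\cap\mathcal Z$, then $Q(M)\subset\partial Q$.*

*Proof.* For the first claim we may assume $M\in\mathcal U$. Any $k$ independent elements are together incident to at least $k$ vertices. Hall's marriage theorem therefore matches each basis to the four vertices, which proves the claim.

Now let $M\in\mathcal B\cap\mathcal Z$. If $M$ has a loop, a coordinate vanishes on $Q(M)$, so $Q(M)$ lies in a proper face of $Q$.

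Otherwise $J$ is a basis, and some edge $e$ with ends $a,b$ has $\alpha_{a,e}=0\ne\alpha_{b,e}$. Allow an edge $f$ to be traversed towards its end $i$ when $\alpha_{i,f}\ne0$.

Suppose there is an allowed path from $b$ to $a$. Together with $e$ it forms a cycle $Z$. Starting with $e^-$, the elements of $B_Z$ along this cycle successively span each $j_i$ with $i$ on $Z$. Thus $B_Z$ is a basis of $M$, contradicting $M\in\mathcal Z$.

So the set $A$ of vertices not reachable from $b$ is nonempty and proper. Let $O_A$ consist of the $j_i$ with $i\in A$ and the edges with both ends in $A$. The elements of $\pi^{-1}(O_A)$ lie in the span of $\{j_i:i\in A\}$. All other elements lie in the span of $\{j_i:i\notin A\}$. Hence
$$\sum_{o\in O_A}y_o=|A|\qquad\text{for all }y\in Q(M).$$
On $Q$ this sum is at most $|A|$, and it is not constant because some edge leaves $A$. So $Q(M)$ lies in a proper face. ∎

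Choose a point $\Phi(M)\in Q(M)$ for each $M\in\mathcal B$, and extend affinely to $\Phi:\mathcal B\to Q$. A simplex with largest vertex $M$ maps into $Q(M)$. By Lemma 4.4, sending $\mathcal Z$ to the base point gives a continuous map
$$\overline\Phi:\mathcal B\cup\mathcal Z\longrightarrow Q/\partial Q\cong S^d.$$

### 4.4. A disk for each generic lifting

Every nonzero determinant of four vectors (2) is a constant times a monomial times a product of binomials $x^{Z^+}\pm x^{Z^-}$. To see this, repeatedly expand along rows or columns with one nonzero entry. The remaining matrix has two nonzero entries in each row and column, so it splits into cycles.

Let $H$ be covering, and let $\tau$ be a generic lifting or the zero lifting. Assign a sign to each determinant, factor by factor, as follows. Treat $x_\eta$ as positive for $\eta\in H$ and as zero otherwise. When both monomials of $x^{Z^+}-x^{Z^-}$ are positive, give this factor the sign $\tau(Z)$.

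**Lemma 4.5.** *These signs define an oriented matroid $M(H,\tau)\in\mathcal F$. Moreover, $M(H,\tau)\le M(H',\tau')$ whenever $H\subset H'$, $\tau\le\tau'$ and*
$$Z^+\subset H,\ \ Z^-\not\subset H\quad\Longrightarrow\quad\tau'(Z)=+.\tag{3}$$

*Proof.* If $\tau=0$, the signs are realized by setting $x_\eta=1$ on $H$ and $0$ elsewhere. The rank is 4 because $H$ is covering.

If $\tau$ is generic, the support is that of (2) with generic positive values on $H$ and zero elsewhere. So it is the set of bases of a matroid of rank 4. A three-term relation involves at most six elements, and hence at most six edges. By Lemma 2.1, we can choose positive values of the variables with $\operatorname{sign}\log(x^{Z^+}/x^{Z^-})=\tau(Z)$ for all cycles on these edges. Setting the variables outside $H$ to zero then realizes all signs in the relation. Thus (F1) applies.

Each $g_a$ negates all determinants, so $M(H,\tau)$ is invariant. Under the stated conditions, the sign of each factor for $(H,\tau)$ is zero or equals its sign for $(H',\tau')$. This gives the order relation. ∎

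Note that $M(I,\tau)\in\mathcal U$ has lifting $\tau$, while $M(H,\tau)\notin\mathcal U$ if $H\ne I$. Also, the bases of $M(H,\tau)$ project into $Q_H$, since a nonzero determinant has a nonzero term.

Each nonempty face $F$ of $Q$ is uniquely a sum of faces of the four summands. Write this decomposition as $F=Q_{H_F}$. The set $H_F$ increases with $F$, and
$$Z^+\subset H_F\iff Z^-\subset H_F.\tag{4}$$
Indeed, either inclusion makes the values of a functional defining $F$ weakly monotone around the edges of $Z$, and hence constant on them.

**Lemma 4.6.** *A generic lifting $\sigma$ gives a polyhedral subdivision of $Q$ into cells $Q_H$, ordered by inclusion of the sets $H$, such that every cell satisfies*
$$Z^+\subset H\quad\Longrightarrow\quad\sigma(Z)=+.\tag{5}$$

*Proof.* This is the Cayley trick. The vectors $(\mathbf e_a,\mathbf e_o)\in\mathbb R^4\times\mathbb R^O$, for $(a,o)\in I$, span a pointed cone. Their signed circuits are the pairs $(Z^+,Z^-)$. By (F2), $\sigma$ defines a lifting of their oriented matroid by an element $p$.

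In the tiling from (F4), the tiles at the vertex $0$ give a subdivision of the cone. Its cells are spanned by the zero sets $H$ of the nonnegative covectors positive at $p$. Orthogonality with the lifted circuits gives (5).

Now intersect with $\{(1,1,1,1)\}\times\mathbb R^O$. The cone spanned by $H$ meets this space exactly when $H$ is covering. In that case the intersection is $Q_H$, and it meets the relative interior of the cone. ∎

Give the ball $D=Q\times[0,1]$ its product cell structure, with the top $Q\times\{1\}$ subdivided as in Lemma 4.6. Label its cells by
$$F\times\{0\}\mapsto M(H_F,0),\qquad F\times[0,1]\mapsto M(H_F,\sigma),\qquad Q_H\times\{1\}\mapsto M(H,\sigma).$$
Since $Q_H\subset F$ implies $H\subset H_F$, conditions (3)–(5) show that the labelling preserves order. It therefore defines a simplicial map
$$\psi_\sigma:D\to\mathcal C$$
on the barycentric subdivision.

By (5), no cell $Q_H$ of the subdivision has $H=I$. So only two cells have labels outside $\mathcal B$. These are $D$, labelled $M(I,\sigma)$, and $Q\times\{0\}$, labelled $M(I,0)\in\mathcal Z$. In particular, $\psi_\sigma(\partial D)\subset\mathcal B\cup\mathcal Z$.

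Let $z_\sigma$ be the image of the fundamental chain of $D$.

**Lemma 4.7.** *The class of $z_\sigma$ in $H_{d+1}(\mathcal C,\mathcal B\cup\mathcal Z)$ is nonzero.*

*Proof.* The map $\overline\Phi\psi_\sigma:\partial D\to S^d$ sends the bottom to the base point. It does the same to each side $F\times[0,1]$, because $\Phi\psi_\sigma$ maps that side into the proper face $F$.

On the top, $\Phi\psi_\sigma$ is a map $Q\to Q$ taking every face into itself. A straight-line homotopy joins it to the identity as a map of the pair $(Q,\partial Q)$. So $\overline\Phi\psi_\sigma$ has odd degree. Hence $\partial z_\sigma$ is nonzero in $H_d(\mathcal B\cup\mathcal Z)$. ∎

*Proof of Theorem 4.1.* The chain complex of $(\mathcal C,\mathcal B\cup\mathcal Z)$ is generated by the simplices whose largest vertex $M$ lies in $\mathcal U$ and has $\tau_M\ne0$. By Lemma 4.3, it splits as a direct sum according to the component of $L(\Gamma)$ containing $\tau_M$.

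Choose generic liftings $\sigma_1,\dots,\sigma_c$ in different components. The classes $[z_{\sigma_i}]$ are nonzero and lie in different summands, so they are linearly independent.

Modulo chains in $\mathcal B$, the boundary of $z_\sigma$ is the image of $Q\times\{0\}$, which does not depend on $\sigma$. Thus the chains $z_{\sigma_i}-z_{\sigma_1}$, for $2\le i\le c$, are relative cycles of $(\mathcal C,\mathcal B)$. Their classes are independent, because their images in $H_{d+1}(\mathcal C,\mathcal B\cup\mathcal Z)$ are. Lemma 4.2 gives $b(\mathcal F)\ge c-1$, and (F5) completes the proof. ∎

## 5. Proof of Theorem A

Put $\Delta(r,n)=b(\mathrm{MacP}(r,n))-\binom nr$. An oriented matroid is fixed by reorientation of its last element exactly when that element is a loop or a coloop. For $0<r<n$, the fixed poset is therefore
$$\mathrm{MacP}(r,n-1)\sqcup\mathrm{MacP}(r-1,n-1).$$
By (F5),
$$\Delta(r,n)\ge\Delta(r,n-1)+\Delta(r-1,n-1).$$
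Since $\Delta(0,n)=\Delta(n,n)=0$, the function $\Delta$ is nonnegative. It is therefore also nondecreasing in both rank and corank.

Let $4\le r\le n-4$. By duality we may assume $n-r\ge n/2$. Put $N=\lfloor(n/2-18)/58\rfloor$. For large $n$, Theorems 3.1 and 4.1 give
$$\Delta(r,n)\ge\Delta(4,58N+22)\ge2^{4N}-1-\binom{58N+22}{4}\ge2^{n/30},$$
because $4N=n/29-O(1)$. ∎

## 6. Uniform oriented matroids without simplicial topes

Let $B$ be a basis of a uniform chirotope $\chi$. Its *fundamental matrix* has entries
$$\chi(S,a)\chi(S,b),\qquad a\in B,\quad b\notin B,\quad S=B-a.$$
The set $B$ supports the facets of a simplicial tope exactly when its fundamental cocircuits can all be made nonnegative by reorientation [B+, §7.3]. Equivalently, its fundamental matrix has rank one.

As in [GK], we start from Hall's example [Ha]: **there is a uniform oriented matroid of rank 4 on 13 elements with an element $p$ that supports no facet of a simplicial tope.** To preserve uniformity, we replace the parallel connections of [GK] by a product of complete flags. This product is in the spirit of the unions of Lawrence and Weinberg.

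### 6.1. Flags

A *flag* on a finite set $X$ is an alternating $\pm$-valued function $\varphi$ on tuples of distinct elements, of all lengths, such that for every $S\subset X$ the tournament
$$t_S(a,b)=\varphi(S)\varphi(S,a)\varphi(S,b)\varphi(S,a,b)$$
on $X\setminus S$ is transitive. The ordering of $S$ does not affect $t_S$.

Transitivity makes $\varphi(S,\cdot,\cdot)$ a reorientation of the rank 2 chirotope of a linear order. By (F1), each *level* of a flag, meaning its restriction to tuples of one length, is a uniform chirotope. One example of a flag is the function that is positive on all increasing tuples.

Transitivity is equivalent to requiring that the three signs
$$\varphi(S,a,b)\varphi(S,c),\qquad\varphi(S,b,c)\varphi(S,a),\qquad\varphi(S,c,a)\varphi(S,b)\tag{6}$$
are never all equal. Suppose two consecutive levels have the form $\chi(\cdot)$ and $\chi(\cdot,p)$ for a uniform chirotope $\chi$ on $X\cup\{p\}$. Then this requirement is a three-term relation of $\chi$, so it holds.

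For $B\subset X$, define the matrix
$$T_B=\big(t_{B-a}(a,b)\big)_{a\in B,\ b\notin B}.$$
With $S=B-a$, we have
$$\varphi(S,a)\varphi(S,b)=\lambda_a\,T_B(a,b)\,\mu_b,\tag{7}$$
where $\lambda_a=\varphi(S)\varphi(S,a)$ and $\mu_b=\varphi(B)\varphi(B,b)$. So $T_B$ has the same rank as the fundamental matrix of $B$.

Call a level $k$, with $0<k<|X|$, *rigid* if $T_B$ is nonconstant for every $k$-set $B$.

**Lemma 6.1.** *There is a flag on 12 elements whose level 3 is rigid.*

*Proof.* Let $\chi$ be Hall's chirotope on $X\cup\{p\}$. Use $\chi(\cdot)$ as level 4 and $\chi(\cdot,p)$ as level 3. Uniform oriented matroids have uniform single-element extensions and liftings. Obtain lower levels by repeatedly extending and contracting the new element, and higher levels by repeatedly lifting and deleting it. By (6), this gives a flag.

Suppose $T_B$ is constant for a 3-set $B$. In the fundamental matrix of $B\cup\{p\}$ in $\chi$, the row of $p$ is $(\mu_b)_b$. By (7), every other row is $\pm(\mu_b)_b$. So $p$ supports a facet of a simplicial tope, a contradiction. ∎

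### 6.2. Products

Take flags on disjoint sets $X,Y$ and signs $\beta_0,\dots,\beta_{|X|-1}$. For tuples $A$ in $X$ and $C$ in $Y$, put
$$\varphi(A,C)=(\beta_0\cdots\beta_{|A|-1})^{|C|}\,\varphi_X(A)\varphi_Y(C),$$
and extend by alternation. Substitution shows that the tournament $t_{A\cup C}$ has the following description.

* On $Y\setminus C$ it equals $t_C$.
* On $X\setminus A$ it equals $\pm t_A$, with a sign depending only on $|A|$ and $|C|$.
* For $x\in X\setminus A$ and $y\in Y\setminus C$, it has $t_{A\cup C}(x,y)=\beta_{|A|}$.

This tournament is transitive, so $\varphi$ is a flag. For $B=A\cup C$ with $|A|=i$,
$$T_B=\begin{pmatrix}\pm T_A&\beta_{i-1}\\-\beta_i&T_C\end{pmatrix}.\tag{8}$$
Here the off-diagonal blocks are constant, and empty blocks are omitted.

**Lemma 6.2.** *For every $q\ge50$, there is a flag on $q$ elements in which every level $k$ with $24<k<q-24$ is rigid.*

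*Proof.* For a flag $Y$ and a sign $\epsilon$, let $P_\epsilon(Y)$ be the product of the flag $X$ of Lemma 6.1 with $Y$, using $\beta_i=\epsilon$ for $i<3$ and $\beta_i=-\epsilon$ for $i\ge3$.

Suppose that $12<|B|<|Y|$ and that $T_B$ is constant. Write $B=A\cup C$ and $i=|A|$. Rigidity excludes $i=3$. For every other $i$ with $0<i<12$, the two off-diagonal blocks of (8) have opposite signs. So $i\in\{0,12\}$, and in both cases the remaining off-diagonal block equals $-\epsilon$. Thus $T_B$ and its nonempty block $T_C$ are both constantly $-\epsilon$.

Now take any flag $Y$ on $q-24$ elements and form $P_-(P_+(Y))$. Suppose $T_B$ is constant and $24<|B|<q-24$. Let $C$ be the part of $B$ in $P_+(Y)$. The preceding paragraph shows that $T_C$ is constantly $+$. But $12<|C|<|Y|$, so the same paragraph applied to $P_+(Y)$ shows that $T_C$ is constantly $-$. This is a contradiction. ∎

*Proof of Theorem B.* The hypothesis implies $q\ge98$. Take the iterated product of three copies of the flag from Lemma 6.2, with all $\beta_i=+$. Its level $r$ is a uniform chirotope on $3q$ elements.

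Let $B=B_1\cup B_2\cup B_3$ be an $r$-set. By (8), $T_B$ has diagonal blocks $\pm T_{B_i}$ and constant off-diagonal blocks.

If every $|B_i|$ were at most 24 or at least $q-24$, we would have $r\le q+48$ or $r\ge2q-48$. So some $|B_i|$ is a rigid level, and its diagonal block is nonconstant.

Since $q<r<2q$, the other two copies together contain an element of $B$ and an element outside $B$. These give a row of $T_B$ that is constant on the columns of our block, and a column that is constant on its rows. If $T_B$ had rank one, the block would therefore be constant.

Hence no fundamental matrix has rank one, and there is no simplicial tope. For the last assertion of the theorem, take $q=r-49$. ∎
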